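\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\JJ}{\mathfrak{J}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Isom}{Isom}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

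\begin{document}
\title{Sparse Subspaces and Spectral Gaps of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for large $n$, every finite-volume quaternionic hyperbolic $n$-manifold and every arithmetic real hyperbolic $n$-manifold has spectral gap $O(n)$. In particular, no sequence of such manifolds approaches the optimal gap, which has order $n^2$.
\end{abstract}

\maketitle

\section{Introduction:}

Let $X$ be a symmetric space of non-compact type and rank one, with volume entropy $\delta$. The spectrum of the Laplacian on $X$ begins at $\delta^2/4$, and by a theorem of Cheng \cite{Cheng}, the first non-zero eigenvalue $\lambda_1$ of a closed quotient of $X$ is at most $\delta^2/4 + o(1)$ as the volume grows. Buser \cite{Buser} conjectured that this bound is asymptotically attained when $X$ is the hyperbolic plane. Hide and Magee \cite{HideMagee} proved the conjecture by means of random covers. The surfaces can be taken to be arithmetic \cite{LouderMagee}, and in fact the spectral gaps of arithmetic surfaces are dense in $[0,1/4]$ \cite{Magee}. The same problem can be posed for any $X$. It asks for the largest limit point of what Sarnak \cite{Sarnak} calls the bass note spectrum, and we fix the following terminology for it.

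\begin{definition}
A family of finite-volume quotients of $X$ \emph{attains the optimal gap} if it contains a sequence $M_i$ such that
\begin{enumerate}
\item $\vol(M_i) \rightarrow \infty$, and
\item $\liminf \lambda_1(M_i) \geq \delta^2/4$.
\end{enumerate}
\end{definition}

For real hyperbolic space $\Hyp^n_\RR$ the optimal gap is $(n-1)^2/4$, and for quaternionic hyperbolic space $\Hyp^n_\HH$ it is $(2n+1)^2$. It is known that principal congruence towers do not attain it in high dimensions. Burger, Li, and Sarnak \cite{BLS} showed that a totally geodesic submanifold of small codimension forces small eigenvalues in sufficiently deep congruence covers. In the other direction, Bergeron and Clozel \cite{BC} showed that the small eigenvalues of a congruence quotient of $\Hyp^n_\RR$ can only have the form $j(n-1-j)$. These results do not say whether any such eigenvalue occurs on a given manifold. They leave open the method that succeeds in dimension two, which is to start from a small orbifold with a large gap and to pass to non-congruence covers. They also leave open the possibility of varying the commensurability class.

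In this paper, we show that neither method can succeed when $n$ is large, because a small eigenvalue is present on every arithmetic orbifold, including the smallest ones. For $\Hyp^n_\HH$ with $n$ large, this settles the problem completely: the family of all finite-volume quotients does not attain the optimal gap. For $\Hyp^n_\RR$ with $n$ large, it settles the problem for arithmetic manifolds, and a second argument settles it for the non-arithmetic manifolds obtained by gluing along totally geodesic hypersurfaces. We do not treat arbitrary non-arithmetic real hyperbolic manifolds, and we prove nothing about small $n$.

\section{Summary of Main Results:}

In all of the statements below, $n_0$ is an absolute constant. It can be computed from the proof, but we have not tried to optimize it. Lattices may have torsion and need not be cocompact or congruence.

\begin{theorem}\label{Quaternionic}
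Let $n \geq n_0$. Every lattice $\Gamma$ in $\Isom(\Hyp^n_\HH)$ satisfies
\begin{align*}
\lambda_1(\Gamma) \leq 32n - 48 + 2^{-n/8}.
\end{align*}
In particular, the finite-volume quotients of $\Hyp^n_\HH$ do not attain the optimal gap $(2n+1)^2$.
\end{theorem}

\noindent Kostant's description of the spherical unitary dual \cite{Kostant} gives $\lambda_1(\Gamma) \geq 8n$, so the spectral gap of every such lattice is determined up to a factor of $4$.

For $n \geq 8$, an arithmetic lattice in $\Isom(\Hyp^n_\RR)$ comes either from a quadratic form, in which case it is said to be of \emph{simplest type}, or from a skew-Hermitian form over a quaternion division algebra. The second possibility occurs only for odd $n$.

\begin{theorem}\label{Real}
Let $n \geq n_0$. Every arithmetic lattice $\Gamma$ in $\Isom(\Hyp^n_\RR)$ satisfies
\begin{align*}
\lambda_1(\Gamma) \leq \begin{cases} n - 2 + 2^{-n/8} & \text{if $\Gamma$ is of simplest type,} \\ 2n - 6 + 2^{-n/8} & \text{otherwise.}\end{cases}
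\end{align*}
In particular, the arithmetic quotients of $\Hyp^n_\RR$ do not attain the optimal gap $(n-1)^2/4$.
\end{theorem}

\noindent The theorem of Bergeron and Clozel removes the error term and shows that the first bound is sharp.

\begin{corollary}\label{Exact}
Let $n \geq n_0$. Every closed arithmetic real hyperbolic $n$-manifold has $n-2$ or $2n-6$ as a Laplace eigenvalue, and those of simplest type have the eigenvalue $n-2$. If $n$ is even, then the largest value of $\lambda_1$ on closed arithmetic real hyperbolic $n$-manifolds is exactly $n-2$.
\end{corollary}

Our last theorem makes no arithmetic hypothesis. It applies to the manifolds of Gromov and Piatetski-Shapiro \cite{GPS}, Belolipetsky and Thomson \cite{BT}, and Gelander and Levit \cite{GL}, and to all of their finite covers.

\begin{theorem}\label{Embedded}
Let $n \geq n_0$. If a finite-volume real hyperbolic $n$-manifold $M$ contains a properly embedded totally geodesic hypersurface of finite volume, then $\lambda_1(M) \leq n - 2 + 2^{-n/8}$.
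\end{theorem}

As in \cite{BLS}, the eigenvalues come from totally geodesic subspaces. However, we do not need these subspaces to be embedded or to have large collars, so we do not need to pass to a cover. We show in Section \ref{Arrangements} that it is enough for them to have small volume relative to the ambient orbifold. For disjoint hyperplanes, this follows from a packing argument (Section \ref{Disjoint}). For an arithmetic group, we
\begin{enumerate}
\item find an invariant Hermitian lattice with controlled localizations (Sections \ref{InvariantLattices} and \ref{LocalDensities}),
\item use strong approximation to show that it represents a small value, and Siegel's mean value formula to show that the corresponding subspaces are sparse (Section \ref{StrongApproximation}), and
\item account for the similitudes in the group that do not preserve the lattice (Section \ref{Similitudes}).
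\end{enumerate}
\noindent The saving comes from the volume of the unit ball in high dimensions. Most of the work lies in making the estimates uniform in the number field, the algebra, and the form.

\section{Notation:}

The following conventions are in force everywhere below.

\medskip
\begin{tabular}{ll}
$\FF$ & the real numbers $\RR$ or the Hamilton quaternions $\HH$. \\
$X = \Hyp^n_\FF$ & hyperbolic space over $\FF$, scaled to have maximal sectional curvature $-1$. \\
$\delta$ & the volume entropy of $X$, equal to $n-1$ if $\FF = \RR$ and to $4n+2$ if $\FF = \HH$. \\
$\EE$ & the average over $\Gamma \backslash X$ of a function invariant under a lattice $\Gamma$. \\
$\lambda_1(\Gamma)$ & the infimum of $\EE|\nabla f|^2/\EE f^2$ over $\Gamma$-invariant $f \neq 0$ with $\EE f = 0$. \\
$k$ & a totally real number field of degree $d$ and discriminant $\Delta$, with adele ring $\Ad$. \\
$\oo_\pp$, $\pi$, $q$ & the integers of $k_\pp$, a uniformizer, and the order of the residue field. \\
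$\tr$ & the reduced trace. \\
$C$ & a positive absolute constant, which may change from line to line.
\end{tabular}
\medskip

\noindent We assume throughout that $n$ is larger than a suitable absolute constant. The spectrum of $\Gamma \backslash X$ below $\delta^2/4$ is discrete, so if $\lambda_1(\Gamma) < \delta^2/4$, then $\lambda_1(\Gamma)$ is a positive eigenvalue with a square-integrable eigenfunction.

\section{Arrangements and Their Densities:}\label{Arrangements}

Let $Y \cong \Hyp^{n-c}_\FF$ be a totally geodesic subspace of $X$, of real codimension $\kappa = c \dim_\RR \FF$. In normal coordinates around $Y$, the volume element of $X$ is $J(r)\,dr$ times the standard measure on the unit normal bundle of $Y$, where
\begin{align*}
J(r) = (\sinh r)^{\kappa - 1} (\cosh r)^{\delta + 1 - \kappa}.
\end{align*}

\begin{definition}
An \emph{arrangement} of codimension $\kappa$ for a lattice $\Gamma$ is a non-empty, locally finite, $\Gamma$-invariant set $\cA$ of such subspaces. Its \emph{density} is
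\begin{align*}
\rho(\cA) = \frac{1}{\vol(\Gamma' \backslash X)} \sum_{Y \in \Gamma' \backslash \cA} \vol(\Gamma'_Y \backslash Y),
\end{align*}
where $\Gamma'$ is any torsion-free subgroup of finite index in $\Gamma$, and $\Gamma'_Y$ is the stabilizer of $Y$.
\end{definition}

\noindent The density does not depend on $\Gamma'$. It is preserved by isometries and is subadditive under unions. Writing $\omega_\kappa$ for the measure of the unit sphere in $\RR^\kappa$, unfolding gives
\begin{align}\label{Unfolding}
\EE\, \#\{Y \in \cA : \dist(\cdot, Y) \leq R\} = \rho(\cA)\, \omega_\kappa \int_0^R J(r)\, dr.
\end{align}
The subspaces in the next lemma may intersect in any way.

\begin{lemma}\label{TestFunction}
Suppose that $\Gamma$ has an arrangement $\cA$ of codimension $\kappa \leq 8$ with $\rho(\cA) \leq 2^{-\delta/3}$. Then
\begin{align*}
\lambda_1(\Gamma) \leq \kappa(\delta - \kappa) + 2^{-n/8}.
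\end{align*}
\end{lemma}

\begin{proof}
Put $a = \delta - \kappa$ and $u(r) = (\cosh r)^{-a}$. Since $u' = -au\tanh r$ and $J'/J = (\kappa - 1)\coth r + (a+1)\tanh r$, we have $(Ju')' = -\kappa a J u$. Moreover $u'(0) = 0$ and $uu' \leq 0$, so integration by parts gives
\begin{align}\label{Ray}
\int_0^T (u')^2 J\, dr \leq \kappa a \int_0^T u^2 J\, dr \qquad (0 \leq T \leq \infty).
\end{align}

Let $r(x)$ be the distance from $x$ to the union of the members of $\cA$, and let $f(x) = u(r(x))$. This function is bounded, Lipschitz, and $\Gamma$-invariant. For a unit normal vector $\xi$ to a member of $\cA$, let $T(\xi)$ be the supremum of those $t$ for which $r(\exp t\xi) = t$. Almost every point of $X$ is equal to $\exp t\xi$ for exactly one pair with $0 < t < T(\xi)$. Consequently, for any measurable $\phi \geq 0$,
\begin{align}\label{CutLocus}
\EE\, \phi(r) = \frac{1}{\vol(\Gamma' \backslash X)} \int \left( \int_0^{T(\xi)} \phi(t) J(t)\, dt \right) d\xi,
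\end{align}
where $\xi$ runs over the unit normal vectors modulo $\Gamma'$. As $|\nabla r| = 1$ almost everywhere, \eqref{Ray} implies that $\EE |\nabla f|^2 \leq \kappa a\, \EE f^2$.

It remains to show that the mean of $f$ is small. Define $R$ by $\cosh R = 2^{1/6}$, and let $\alpha$ be the proportion of $\Gamma \backslash X$ on which $r \leq R$. By \eqref{Unfolding},
\begin{align*}
\alpha \leq C \rho(\cA) (\cosh R)^\delta \leq C 2^{-\delta/6}.
\end{align*}
Next, $u^2 J = (\sinh r)^{\kappa - 1}(\cosh r)^{\kappa + 1 - \delta} \leq (\cosh r)^{16 - \delta}$, and the integral of $u^2J$ over $[0,1/\delta]$ is at least $\delta^{-8}/C$. Hence
\begin{align*}
\beta := \frac{\int_R^\infty u^2 J\, dr}{\int_0^\infty u^2 J\, dr} \leq C \delta^8 2^{-\delta/6}.
\end{align*}
For $T > R$, the ratio $\int_R^T u^2J \big/ \int_0^T u^2 J$ increases with $T$, so it is at most $\beta$. By \eqref{CutLocus}, $\EE(f^2 1_{r > R}) \leq \beta\, \EE f^2$. Applying the Cauchy--Schwarz inequality on each of the sets $r \leq R$ and $r > R$, we obtain
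\begin{align*}
(\EE f)^2 \leq \left(\sqrt{\alpha} + \sqrt{\beta}\right)^2 \EE f^2 \leq C\delta^8 2^{-\delta/6}\, \EE f^2.
\end{align*}
The test function $f - \EE f$ now gives $\lambda_1(\Gamma) \leq \kappa a\, (1 - C \delta^8 2^{-\delta/6})^{-1}$. Since $\delta \geq n - 1$, the claim follows.
\end{proof}

\section{Disjoint Hyperplanes:}\label{Disjoint}

The simplest arrangements of small density are those in which no two members meet. The disjointness of the shadows in the next proof is the observation behind Basmajian's identity \cite{Basmajian}.

\begin{lemma}\label{Packing}
Let $\cA$ be an arrangement of pairwise disjoint hyperplanes in $\Hyp^n_\RR$, of finite density. Then
\begin{align*}
\rho(\cA) \leq \frac{n(n+1)}{2^{n/2} - 1}.
\end{align*}
\end{lemma}

\begin{proof}
We use the hyperboloid model, and call the components of the complement of $\bigcup \cA$ chambers. Outward unit normals $v, v'$ to distinct walls of a chamber satisfy $\langle v, v' \rangle \leq -1$.

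Let $p(r)$ be the proportion of unit normal vectors to $\cA$ whose geodesic rays meet no other member of $\cA$ up to time $r$. We claim that
\begin{align}\label{Survival}
p(r) \geq 1 - (\tanh r)^{n-2}.
\end{align}
Fix a chamber and a wall $Y = v^\perp$. The inward ray $y \cosh t - v \sinh t$ from $y \in Y$ meets another wall $Y' = (v')^\perp$ exactly when $\tanh t = g(y)$, where $g(y) = \langle y, v' \rangle/\langle v, v' \rangle$. Call $\{g < 1\}$ the shadow of $Y'$. The half-spaces behind distinct walls are disjoint, and a ray that enters one of them stays there, so distinct walls have disjoint shadows.

If $Y, Y'$ are at positive distance, then $g$ is a positive multiple of $\cosh \dist(\cdot, y_0)$ for some $y_0 \in Y$. The ball $\{\cosh \dist(\cdot, y_0) \leq z\}$ has volume proportional to $\int_1^z (w^2 - 1)^{(n-3)/2}\, dw$. Rescaling $w$ shows that $\vol\{g \leq s\} \leq s^{n-2} \vol\{g < 1\}$ for $0 < s < 1$. If $Y, Y'$ are asymptotic, then the sets $\{g \leq s\}$ are concentric horoballs, and the same inequality holds, with equality, modulo their stabilizer. Summing over the shadows modulo the stabilizer of $Y$ and the chamber proves \eqref{Survival}.

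Now define $R$ by $\sinh R = 1$, and let $x$ be a point of a chamber. A wall at distance $r_i < R$ from $x$ has outward normal $v_i = x \sinh r_i + e_i \cosh r_i$, with $e_i$ a unit tangent vector at $x$. For two such walls,
\begin{align*}
\langle e_i, e_j \rangle \cosh r_i \cosh r_j \leq \sinh r_i \sinh r_j - 1 < 0.
\end{align*}
At most $n+1$ vectors in $\RR^n$ have pairwise negative inner products. Thus at most $n + 1$ normal segments of length less than $R$ reach $x$ without crossing a member of $\cA$. By \eqref{Survival} we have $p \geq 1/2$ on $[0,R]$, and so averaging over $x$ gives
\begin{align*}
n + 1 \geq 2\rho(\cA) \int_0^R p(r) (\cosh r)^{n-1}\, dr \geq \rho(\cA) \int_0^R (\cosh r)^{n-1} \sinh r\, dr = \rho(\cA)\, \frac{2^{n/2} - 1}{n}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Embedded}]
The lifts of the hypersurface form an arrangement of disjoint hyperplanes. Its density is at most $2^{-\delta/3}$ by Lemma \ref{Packing}, so Lemma \ref{TestFunction} applies with $\kappa = 1$.
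\end{proof}

\section{Hermitian Forms and Arithmetic Groups:}\label{Forms}

We recall the description of the lattices in Theorems \ref{Quaternionic} and \ref{Real}; see \cite{Morris}. Every lattice in $\Isom(\Hyp^n_\HH)$ is arithmetic, by the theorems of Corlette \cite{Corlette} and Gromov and Schoen \cite{GS}.

Let $D$ be $k$ or a quaternion division algebra over $k$, with its standard involution $a \mapsto \overline{a}$. Let $V$ be a right $D$-vector space with a non-degenerate form $h$ satisfying
\begin{align*}
h(xa, yb) = \overline{a}\, h(x,y)\, b, \qquad h(y,x) = \epsilon\, \overline{h(x,y)}, \qquad \epsilon = \pm 1.
\end{align*}
There are three cases. The last four columns of the table are explained below.
\begin{align*}
\begin{array}{l|llll|llll}
& \FF & D & \epsilon & \dim_D V & t & c & \kappa & s \\ \hline
\text{I} & \RR & k & +1 & n+1 & 1 & 1 & 1 & 1 \\
\text{II} & \RR & \text{split at all real places} & -1 & (n+1)/2 & 1 & 2 & 2 & 3 \\
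\text{III} & \HH & \text{ramified at all real places} & +1 & n+1 & 2 & 2 & 8 & 6
\end{array}
\end{align*}
At a place $v$ where a quaternion algebra $D$ splits, Morita equivalence identifies $V_v$ with $W^2$. Here $W$ carries a symmetric form if $\epsilon = -1$ and an alternating form if $\epsilon = +1$, and $h(x,y)$ is $\left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$ times the matrix of inner products of the components of $x$ and $y$. In all three cases, each real place thus gives a Hermitian space $\FF^{n+1}$. We require it to have signature $(n,1)$ at one place $v_0$, and to be positive definite at the others.

Let $GU(V)$ be the group of $D$-linear maps $g$ such that $h(gx,gy) = \nu(g) h(x,y)$ for some \emph{multiplier} $\nu(g) \in k^\times$. The place $v_0$ embeds $GU(V)/k^\times$ in $\Isom(X)$. For $n \geq 8$, every arithmetic lattice is conjugate to a group $\Gamma$ that is commensurable with the image of the isometry group of a lattice in such a space $V$. Any such $\Gamma$ is contained in $GU(V)/k^\times$, since this is the commensurator \cite{Borel}. We fix $\Gamma$ for the rest of the paper. Let $G$ be the simply connected $k$-group of $h$, which is $\operatorname{Spin}(V,h)$ in cases I and II and $SU(V,h)$ in case III. Since $G(k_{v_0})$ is not compact, strong approximation says that $G(k)$ is dense in the finite adelic points of $G$ \cite[Theorem 7.12]{PR}.

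Our subspaces will be the orthogonal complements of $t$-tuples of vectors. For $x, y \in V^t$, write $h(x,y)$ for the matrix $(h(x_a,y_b)) \in \Mat(t,D)$. Let $a^*$ be the conjugate transpose of $a$, and put
\begin{align*}
S = \{a \in \Mat(t,D) : a^* = \epsilon a\}, \qquad \tau(a) = a + \epsilon a^*, \qquad Q(x) = h(x,x) \in S.
\end{align*}
Then $Q(x + y) = Q(x) + Q(y) + \tau(h(y,x))$. We have $\dim_k S = s$, and we set
\begin{align*}
N = \dim_k V^t = \kappa(n+1), \qquad \theta = \frac{N}{2s}.
\end{align*}
At each real place, $V^t$ becomes the space of $c$-tuples in $\FF^{n+1}$, $S$ becomes the space of Hermitian $c \times c$ matrices over $\FF$, and $Q$ becomes the Gram matrix. We order such matrices by positive definiteness. If $Q(x) > 0$ at $v_0$, then the orthogonal complement of $x$ defines a subspace $Y_x \subset X$ of real codimension $\kappa$.

Finally, we fix measures. The spaces $V^t$ and $S$ carry the non-degenerate $k$-bilinear forms $\tr h(x,y)$ and $\tr(ab)$. On a completion of a space with bilinear form $b$ we use the measure $|\det b|_v^{1/2}\, dx_1\, dx_2 \cdots$, where $dx_j$ is Lebesgue measure or gives $\oo_\pp$ volume $1$. An $\oo_\pp$-lattice $L$ with dual $L^\vee$ then satisfies $\vol(L)\vol(L^\vee) = 1$. If $\mu \in S$ is invertible, then $Q$ is a submersion along the fiber
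\begin{align*}
Z_\mu = \{x : Q(x) = \mu\},
\end{align*}
and we give $Z_\mu(k_v)$ the quotient measure. By the product formula, the Tamagawa measure on $Z_\mu(\Ad)$ is $\Delta^{-(N-s)/2}$ times the product of these local measures.

\section{Invariant Lattices:}\label{InvariantLattices}

Fix a maximal order $\OO$ of $D$. For a prime $\pp$ of $k$, let $\PP$ be the Jacobson radical of $\OO_\pp$. Call $\pp$ \emph{ramified} if $D_\pp$ is a quaternion division algebra; at the other primes, $\PP = \pi \OO_\pp$. Call $\gamma \in \Gamma$ \emph{even} or \emph{odd} at $\pp$ according to the parity of $\ord_\pp \nu(\gamma)$, which does not depend on the representative of $\gamma$. We write $[\Lambda]$ for the class of an $\OO_\pp$-lattice $\Lambda \subset V_\pp$ modulo scaling by $k_\pp^\times$. Comparing the ideals generated by $h(\Lambda, \Lambda)$ and $h(\gamma \Lambda, \gamma\Lambda)$ shows that a similitude fixing $[\Lambda]$ must be even at $\pp$.

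The first step of the following proof is the classical reduction of an invariant lattice to one with two Jordan components, as in Feit \cite{Feit}.

\begin{lemma}\label{LocalLattice}
For each $\pp$, there are an $\OO_\pp$-lattice $\Lambda_\pp \subset V_\pp$ and an integer $i \in \{0,-1\}$ such that every element of $\Gamma$ that is even at $\pp$ fixes $[\Lambda_\pp]$, and such that
\begin{align*}
L_\pp = \Lambda_\pp^t, \qquad \JJ = \Mat(t, \PP^i), \qquad \fS_\pp = \JJ \cap S_\pp
\end{align*}
have the following properties.
\begin{enumerate}
\item $h(L_\pp, L_\pp) \subset \JJ$.
\item There are $x_1, \ldots, x_{18} \in L_\pp$ such that $y \mapsto (h(y,x_a))_a$ maps $L_\pp$ onto $\JJ^{18}$.
\item $4\fS_\pp \subset Q(L_\pp) \subset \fS_\pp$.
\end{enumerate}
These can be chosen so that the $\Lambda_\pp$ are the localizations of an $\OO$-lattice $\Lambda \subset V$, and $i = 0$ for almost all $\pp$.
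\end{lemma}

\begin{proof}
Let $K$ be the group of similitudes of $V_\pp$ that have unit multiplier and are scalar multiples of elements of $\Gamma$. Each element that is even at $\pp$ has a representative in $K$. Since $\Gamma$ has finite orbits on classes of lattices, $K$ has finite orbits on lattices, and so it preserves a lattice.

Suppose first that $D_\pp$ is $k_\pp$ or a quaternion division algebra. Put $A^\sharp = \{x : h(A,x) \subset \OO_\pp\}$, and choose a $K$-invariant lattice $A$ that is maximal subject to $A \subset A^\sharp$. Let $j$ be minimal such that $A^\sharp \PP^j \subset A$. If $j \geq 2$, then $A + A^\sharp \PP^{j-1}$ is a larger $K$-invariant lattice on which $h$ is integral. Hence
\begin{align*}
A^\sharp \PP \subset A \subset A^\sharp.
\end{align*}
The dimensions of $A/A^\sharp \PP$ and $A^\sharp/A$ over $\OO_\pp/\PP$ add up to $\dim_D V$. If the first is at least as large as the second, take $(\Lambda_\pp, i) = (A, 0)$; otherwise, take $(\Lambda_\pp,i) = (A^\sharp, -1)$. In either case $h(\Lambda_\pp, \Lambda_\pp) \subset \PP^i$, and the quotient of $\Lambda_\pp$ by the radical of $h$ modulo $\PP^{i+1}$ has dimension $m \geq \frac{1}{2}\dim_D V$. Lifting a basis of this quotient, we obtain a sublattice $B$ of rank $m$ whose Gram matrix lies in $\Pi^i GL(m,\OO_\pp)$, where $\Pi$ generates $\PP$. Property (2) follows by grouping $18t$ of the basis vectors into $t$-tuples.

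Every form of dimension at least $5$ over $D_\pp$ is isotropic \cite[Chapters 6 and 10]{Scharlau}. So $B$ has a totally isotropic direct summand of rank $t$. There are therefore $e, e' \in L_\pp$ such that
\begin{align}\label{Pair}
Q(e) = 0, \qquad h(e,e') \in \Pi^i GL(t,\OO_\pp).
\end{align}

If instead $D_\pp = \Mat(2,k_\pp)$, we apply the same argument to the symmetric or alternating space $W$ with $V_\pp = W^2$, using $2t$-tuples in place of $t$-tuples. This again gives (1), (2), and \eqref{Pair}, with $\Pi = \pi$.

To prove (3), choose $a \in \Mat(t,\OO_\pp)$ with $a^* h(e,e') = Q(e')$, and put $e'' = 2e' - ea$. Then $Q(e'') = 4Q(e') - 2\tau(Q(e')) = 0$. As $b$ runs over $\Mat(t,\OO_\pp)$, the element $Q(e + e''b) = \tau(2h(e,e')b)$ runs over $\tau(2\JJ)$, which contains $4\fS_\pp$. The other inclusion follows from (1).

Lastly, take any $\OO$-lattice in $V$. For almost all $\pp$, its localization is self-dual and its class is fixed by $\Gamma$, so it may be used as $A$.
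\end{proof}

We fix such a lattice $\Lambda$, and put $L = \Lambda^t$.

\begin{definition}
A prime $\pp$ is \emph{good} if it does not divide $2$, it is not ramified, and $\Lambda_\pp$ is self-dual for the form $\pi^{-i}h$. We write $\Sigma$ for the finite set of primes that are not good.
\end{definition}

\section{Local Densities:}\label{LocalDensities}

We need two estimates at the finite places. The first compares the volumes of $L_\pp$ and $\fS_\pp$, and gives a small saving at each odd prime of $\Sigma$.

\begin{lemma}\label{Volumes}
Let $\eta_\pp = \vol(L_\pp) \vol(\fS_\pp)^{-\theta}$. Then $2^{|\Sigma|} \prod_\pp \eta_\pp \leq C^{Nd}$.
\end{lemma}

\begin{proof}
Suppose that $\pp$ is not ramified. Then $L_\pp \subset \pi^i L_\pp^\vee$, so $\vol(L_\pp) \leq q^{-iN/2}$. If $\Lambda_\pp$ is not self-dual for $\pi^{-i}h$, then the inclusion is proper and the bound improves by a factor of $q^{-1/2}$. The determinant of the trace form on $\pi^{-i}\fS_\pp$ is a unit times $1$, $2$, or $2^6$ in the three cases, so $\vol(\fS_\pp) \geq |2|_\pp^3\, q^{-is}$. Since $s\theta = N/2$, the powers of $q^i$ cancel in $\eta_\pp$.

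Suppose that $\pp$ is ramified. Write $\OO_\pp = \oo_E \oplus \oo_E \Pi$, where $E/k_\pp$ is the unramified quadratic extension and $\Pi^2 = \pi$. Then $\PP^{-1} = \oo_E \oplus \pi^{-1}\oo_E \Pi$ is the trace dual of $\OO_\pp$. Hence $L_\pp \PP^{-1-i} \subset L_\pp^\vee$, and
\begin{align*}
\vol(L_\pp) \leq q^{-(1+i)N/4}.
\end{align*}
In case II, $\fS_\pp$ is the sum of the trace zero part of $\oo_E$ and $\pi^i \oo_E \Pi$, and has volume $|2|_\pp^{1/2} q^{-1-2i}$. In case III, $\fS_\pp \cong \oo_\pp \oplus \oo_\pp \oplus \PP^i$ has volume $|2|_\pp^3\, q^{-1-2i}$. As $\theta$ is $N/6$ or $N/12$, both values of $i$ give $\eta_\pp \leq |2|_\pp^{-3\theta} q^{-N/12}$.

Thus $\eta_\pp \leq |2|_\pp^{-3\theta}$ for all $\pp$, and $\eta_\pp \leq q^{-1/2}$ for odd $\pp \in \Sigma$. In particular, $2\eta_\pp \leq 1$ for every $\pp \in \Sigma$ not dividing $6$. At most $2d$ primes divide $6$, so the product is at most $4^d\, 2^{3\theta d}$.
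\end{proof}

The second estimate bounds the local density of representations of $\mu$, uniformly in $\mu$.

\begin{lemma}\label{GaussSums}
For every invertible $\mu \in S$,
\begin{align*}
\prod_\pp \vol\left(Z_\mu(k_\pp) \cap L_\pp\right) \leq C^d \prod_\pp \frac{\vol(L_\pp)}{\vol(\fS_\pp)}.
\end{align*}
\end{lemma}

\begin{proof}
For a character $\chi$ of the compact group $\fS_\pp$, let $g(\chi)$ be the average of $\chi(Q(x))$ over $x \in L_\pp$. The volume of $Z_\mu(k_\pp) \cap L_\pp$ is the limit of
\begin{align*}
\vol\{x \in L_\pp : Q(x) \in \mu + \pi^j \fS_\pp\}/\vol(\pi^j \fS_\pp).
\end{align*}
By orthogonality of characters, it is at most $\frac{\vol(L_\pp)}{\vol(\fS_\pp)} \sum_\chi |g(\chi)|$.

Let $e = \ord_\pp 2$, and let $j \geq 0$ be minimal such that $\chi$ is trivial on $\pi^j \fS_\pp$. We claim that $|g(\chi)| \leq q^{-9(j-e)}$. This is trivial unless $j > e$. Expanding $|g(\chi)|^2$ in terms of $Q(x+y) - Q(x)$ shows that it is at most the proportion of $y \in L_\pp$ for which $\chi \circ \tau$ is trivial on $h(y,L_\pp)$. For such $y$, each of the elements $h(y,x_a)$ of Lemma \ref{LocalLattice}(2) lies in the $\oo_\pp$-module
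\begin{align*}
I = \{b \in \JJ : \chi \circ \tau \text{ is trivial on } b \Mat(t,\OO_\pp)\}.
\end{align*}
Since $\tau$ is multiplication by $2$ on $\fS_\pp$, the module $I$ does not contain $\pi^{j-1-e}\JJ$. Its index in $\JJ$ is therefore at least $q^{j-e}$. By Lemma \ref{LocalLattice}(2), the proportion of such $y$ is at most $q^{-18(j-e)}$, which proves the claim.

There are at most $q^{sj} \leq q^{6j}$ characters with a given value of $j$. Hence $\sum_\chi |g(\chi)| \leq q^{9e}(1 - q^{-3})^{-1}$, and the product of these bounds is $2^{9d}\zeta_k(3) \leq C^d$.
\end{proof}

\section{Strong Approximation and a Sparse Arrangement:}\label{StrongApproximation}

We now choose the value $\mu$. For a real place $v$ and a positive $\mu \in S_v$, we measure the size of $\mu$ by
\begin{align*}
\|\mu\|_v = \vol\{a \in S_v : -\mu < a < \mu\}.
\end{align*}
Put $\sigma = \prod_\pp \vol(\fS_\pp)$. The first half of the next proof is an argument of Macbeath \cite{Macbeath}.

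\begin{lemma}\label{SmallValue}
There is $x \in L$ such that $\mu = Q(x)$ is positive at every real place and
\begin{align*}
\prod_{v | \infty} \|\mu\|_v \leq C^d \Delta^{s/2} \sigma^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
The elements of $S$ that lie in $4\fS_\pp$ for all $\pp$ form a lattice $\mathfrak{M}$ in $S \otimes_\QQ \RR$, of covolume $4^{sd}\Delta^{s/2}\sigma^{-1}$. Choose a linear functional that is injective on $\mathfrak{M}$ and positive at all non-zero points of the closure of the totally positive cone. Let $\mu$ minimize it among the totally positive elements of $\mathfrak{M}$. If $\prod_v \|\mu\|_v$ were larger than $2^{sd}$ times the covolume, then Minkowski's theorem would give a non-zero $a \in \mathfrak{M}$ with both $\mu + a$ and $\mu - a$ totally positive. One of these would contradict minimality. So $\mu$ satisfies the required bound.

By Lemma \ref{LocalLattice}(3), $Z_\mu$ has a point in $L_\pp$ for every $\pp$, and it has a point at every real place. It follows that $Z_\mu(k)$ is non-empty. In case I this is the Hasse--Minkowski theorem. In case III it holds because Hermitian forms over $D$ are classified by their dimensions and signatures. In case II, Kneser's theorem states that a locally isotropic skew-Hermitian form of dimension at least $3$ is isotropic. So $h \perp \langle -\mu \rangle$ is isotropic, which implies that $h$ represents $\mu$. See \cite[Chapter 10]{Scharlau} for the last two cases.

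By Witt's theorem, $Z_\mu$ is a homogeneous space of $G$. The stabilizer of a point is the spin or unitary group of its orthogonal complement, which is semisimple and simply connected. Such a group has trivial $H^1$ over $k_\pp$ \cite[Theorem 6.4]{PR}, so $G(k_\pp)$ is transitive on $Z_\mu(k_\pp)$. Given $x_0 \in Z_\mu(k)$, the finite adelic points $g$ of $G$ with $g x_0 \in \prod_\pp L_\pp$ therefore form a non-empty open set. By strong approximation this set contains some $g \in G(k)$, and we take $x = gx_0$.
\end{proof}

Fix a base point $o \in X$. For a positive $\mu \in S_v$, let $\Omega_v(\mu) = Z_\mu(k_v)$ if $v \neq v_0$, and let $\Omega_{v_0}(\mu)$ be the set of $x \in Z_\mu(k_{v_0})$ with $\dist(o,Y_x) \leq 1$.

\begin{lemma}\label{Archimedean}
At every real place, $\vol \Omega_v(\mu) \leq (C/n)^{N/2}\, \|\mu\|_v^{\theta - 1}$.
\end{lemma}

\begin{proof}
An element $g \in GL(c,\FF)$ acts by $x \mapsto xg$ and $\mu \mapsto g^* \mu g$, and it does not change $Y_x$. The factors by which it scales the measures on $V_v^t$ and $S_v$ are powers of $|\det g|$. Evaluating on real scalars shows that the first factor is the $\theta$-th power of the second. Hence $\vol \Omega_v(\mu) = A \|\mu\|_v^{\theta - 1}$, with $A$ independent of $\mu$.

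Integrate this identity over the matrices $\frac{1}{2} < \mu < 1$. The result is at least $AC^{-N}$. On the other hand, it is the volume of a set of $c$-tuples $x$, each component of which satisfies $\langle x_a, x_a \rangle \leq 1$. At $v_0$ we also have $|\langle x_a, o \rangle| \leq \sinh 1$, so the Euclidean norm determined by $o$ satisfies
\begin{align*}
|x_a|^2 = \langle x_a, x_a \rangle + 2|\langle x_a, o \rangle|^2 \leq \cosh 2 < 4.
\end{align*}
In either case, the set lies in a product of $c$ Euclidean balls of radius $2$ and dimension $N/c \geq n$. Our measure is at most $2^{N/2}$ times Lebesgue measure, so its volume is at most $(C/n)^{N/2}$.
\end{proof}

With $\mu$ as in Lemma \ref{SmallValue}, define
\begin{align*}
\cA_0 = \{Y_x : x \in L,\ Q(x) = \mu\}.
\end{align*}
This set is non-empty and is invariant under the isometry group of $\Lambda$. It is locally finite, because $L$ is discrete in $V^t \otimes_\QQ \RR$ and the form is definite at the real places other than $v_0$. So it is an arrangement of codimension $\kappa$.

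\begin{theorem}\label{Sparse}
We have $\rho(\cA_0) \leq 2^{-|\Sigma|}\, \Delta^{-N/4}\, (C/n)^{Nd/2}$.
\end{theorem}

\begin{proof}
We use Siegel's mean value formula, in the adelic form due to Weil \cite{Weil}. We only need the inequality
\begin{align}\label{Siegel}
\int_{G(k) \backslash G(\Ad)} \sum_{x \in Z_\mu(k)} \Phi(g^{-1}x)\, dg \leq \int_{Z_\mu(\Ad)} \Phi
\end{align}
for $\Phi \geq 0$, where both measures are Tamagawa measures. Recall why this holds. The group $G$ and the stabilizers are simply connected, so they have Tamagawa number $1$ \cite{Kottwitz}. By unfolding, the orbit $G(k)x$ contributes the integral of $\Phi$ over $G(\Ad)x$. By the Hasse principle for the stabilizers \cite[Theorem 6.6]{PR}, distinct rational orbits lie in distinct adelic orbits.

Take $\Phi$ to be the indicator function of $\prod_{v | \infty} \Omega_v(\mu) \times \prod_\pp (Z_\mu(k_\pp) \cap L_\pp)$. By strong approximation, the left side of \eqref{Siegel} is
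\begin{align*}
\EE\, \#\{x \in L : Q(x) = \mu,\ \dist(\cdot, Y_x) \leq 1\},
\end{align*}
and by \eqref{Unfolding} this is at least $\rho(\cA_0)/C$. Lemmas \ref{GaussSums}, \ref{SmallValue}, and \ref{Archimedean} bound the right side by
\begin{align*}
\Delta^{-(N-s)/2} \cdot (C/n)^{Nd/2} \left(\Del^{s/2}\sigma^{-1}\right)^{\theta - 1} \cdot \sigma^{-1} \prod_\pp \vol(L_\pp) = \Delta^{-N/4} (C/n)^{Nd/2} \prod_\pp \eta_\pp.
\end{align*}
The theorem now follows from Lemma \ref{Volumes}.
\end{proof}

\section{Similitudes:}\label{Similitudes}

The group $\Gamma$ need not preserve $\cA_0$, and the union of all $\Gamma$-translates of $\cA_0$ may be too dense. This is because $\Gamma$ can contain odd elements at arbitrarily many good primes, in the manner of Atkin--Lehner involutions. We therefore begin with a different group in the commensurability class. Let $\Gamma^*$ be the set of all $g \in GU(V)/k^\times$ such that
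\begin{enumerate}
\item $g$ fixes $[\Lambda_\pp]$ for every good $\pp$, and
\item $g$ preserves the orbit $\Gamma[\Lambda_\pp]$ for every $\pp \in \Sigma$.
\end{enumerate}
By Lemma \ref{LocalLattice}, each orbit $\Gamma[\Lambda_\pp]$ has at most two elements.

\begin{lemma}\label{Star}
The group $\Gamma^*$ is commensurable with $\Gamma$, and $\lambda_1(\Gamma^*) \leq \kappa(\delta - \kappa) + 2^{-n/8}$.
\end{lemma}

\begin{proof}
We estimate an index, in the manner of Borel and Prasad \cite{BP}. The subgroup of $\Gamma^*$ that fixes every $[\Lambda_\pp]$ has index at most $2^{|\Sigma|}$. The multiplier maps it to the group of square classes in $k^\times$ that have even valuation at every prime. That group has order $2^d |\mathrm{Cl}(k)[2]|$. Every ideal class contains an integral ideal of norm at most $\Delta^{1/2}$, so $|\mathrm{Cl}(k)| \leq \zeta_k(2)\Delta \leq 2^d \Delta$. An element of the kernel is represented by an isometry that fixes every $[\Lambda_\pp]$, and so preserves $\Lambda$.

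Thus $\Gamma^*$ has a subgroup of index at most $2^{|\Sigma|} 4^d \Delta$ consisting of isometries of $\Lambda$. Conversely, a finite index subgroup of the isometry group of $\Lambda$ satisfies conditions (1) and (2). So $\Gamma^*$ is commensurable with $\Gamma$. By Theorem \ref{Sparse}, the union $\cA$ of the $\Gamma^*$-translates of $\cA_0$ has density
\begin{align*}
\rho(\cA) \leq 4^d \Delta^{1 - N/4} (C/n)^{Nd/2}.
\end{align*}
Since $N \geq \delta$, this is at most $2^{-\delta/3}$ for large $n$, and Lemma \ref{TestFunction} applies.
\end{proof}

To return to $\Gamma$, we average an eigenfunction. The argument that the average does not vanish is a form of Ihara's lemma.

\begin{lemma}\label{Transfer}
Every positive eigenvalue of the Laplacian on $L^2(\Gamma^* \backslash X)$ is also an eigenvalue on $L^2(\Gamma \backslash X)$.
\end{lemma}

\begin{proof}
Let $f$ be a $\Gamma^*$-invariant eigenfunction with positive eigenvalue. Let $\Gamma_1$ be the subgroup of elements of $\Gamma$ that are even at every good prime. It has finite index, because $\Gamma$ fixes $[\Lambda_\pp]$ for almost all $\pp$, and it is contained in $\Gamma^*$. It suffices to show that $\sum_{\gamma \in \Gamma_1 \backslash \Gamma} f \circ \gamma \neq 0$.

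Suppose not, and choose a minimal non-empty set $E \subset \Gamma_1 \backslash \Gamma$ with $\sum_{\gamma \in E} f \circ \gamma = 0$. It has at least two elements, so there is a good prime $\pp$ at which $E$ splits into non-empty sets $E_0$ and $E_1$ of even and odd cosets. By minimality,
\begin{align*}
F := \sum_{\gamma \in E_0} f \circ \gamma = -\sum_{\gamma \in E_1} f \circ \gamma
\end{align*}
is non-zero. It is an eigenfunction with positive eigenvalue, so it is not constant.

Write $\Gamma[\Lambda_\pp] = \{[\Lambda_\pp], [\Lambda'_\pp]\}$, and let $K_0, K_1$ be the stabilizers of $\Lambda_\pp, \Lambda'_\pp$ in $G(k_\pp)$. Let $K^\pp$ be the compact open subgroup of the finite adelic points of $G$ away from $\pp$ that fixes every class in $\Gamma[\Lambda_{\mathfrak{q}}]$ for all $\mathfrak{q} \neq \pp$. The function $f \circ \gamma$ is invariant under $\gamma^{-1}\Gamma^*\gamma$. The two expressions for $F$ therefore show that it is invariant under both of the groups
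\begin{align*}
G_0 = G(k) \cap K_0 K^\pp, \qquad G_1 = G(k) \cap K_1 K^\pp.
\end{align*}

The stabilizer of $F$ in $\Isom(X)$ is a closed subgroup containing a lattice. By the Borel density theorem its Lie algebra is an ideal, and since $F$ is not constant, this ideal is zero. So the stabilizer is discrete, and $G_0$ has finite index in $\langle G_0, G_1 \rangle$. It follows that $\langle G_0, G_1 \rangle$ preserves an $\OO_\pp$-lattice in $V_\pp$. By strong approximation, that lattice is preserved by both $K_0$ and $K_1$.

As $\pp$ is good, $\Lambda_\pp$ corresponds to a quadratic or symplectic $\oo_\pp$-lattice that is unimodular up to scale, with odd residue characteristic. The group $K_0$ acts irreducibly on its reduction modulo $\pp$, so the only lattices preserved by $K_0$ are the multiples of $\Lambda_\pp$. The same holds for $K_1$ and $\Lambda'_\pp$. Hence $[\Lambda_\pp] = [\Lambda'_\pp]$, which is impossible because these classes are related by an odd element.
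\end{proof}

\section{Proofs of the Main Theorems:}

We can now assemble the results for arithmetic groups.

\begin{proof}[Proof of Theorems \ref{Quaternionic} and \ref{Real}]
By Lemma \ref{Star}, $\lambda_1(\Gamma^*) \leq \kappa(\delta - \kappa) + 2^{-n/8}$. This is less than $\delta^2/4$, so $\lambda_1(\Gamma^*)$ is a positive eigenvalue. By Lemma \ref{Transfer} it is also an eigenvalue for $\Gamma$. The values of $\kappa(\delta - \kappa)$ are as follows.
\begin{align*}
\begin{array}{l|lll}
& \kappa & \delta & \kappa(\delta - \kappa) \\ \hline
\text{I} & 1 & n-1 & n-2 \\
\text{II} & 2 & n-1 & 2n-6 \\
\text{III} & 8 & 4n+2 & 32n-48
\end{array}
\end{align*}
All of the constants $C$ were absolute, so the threshold $n_0$ does not depend on $k$, $D$, $h$, or $\Gamma$.
\end{proof}

For the corollary, we use the theorem of Bergeron and Clozel \cite{BC} in the following form. Suppose that a cocompact lattice in case I or II contains a principal congruence subgroup of the special isometry group of $h$. Then each of its Laplace eigenvalues below $\frac{(n-1)^2}{4} - \frac{1}{4}$ is equal to $j(n-1-j)$ for an integer $j \geq 0$. This theorem rests on Arthur's endoscopic classification, which is not used elsewhere in this paper.

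\begin{proof}[Proof of Corollary \ref{Exact}]
Let $\Gamma \backslash \Hyp^n_\RR$ be a closed arithmetic manifold. Even if $\Gamma$ is not a congruence group, $\Gamma^*$ contains a principal congruence subgroup by its definition. Lemma \ref{Star} and the theorem just quoted show that $\lambda_1(\Gamma^*) = n-2$ in case I, and that $\lambda_1(\Gamma^*) \in \{n-2, 2n-6\}$ in case II. By Lemma \ref{Transfer}, this number is an eigenvalue for $\Gamma$. If $n$ is even, then only case I occurs, so $\lambda_1(\Gamma) \leq n-2$. By the same theorem, equality holds for every torsion-free cocompact principal congruence subgroup.
\end{proof}

\begin{thebibliography}{GPS88}

\bibitem[Bas93]{Basmajian} A. Basmajian. The orthogonal spectrum of a hyperbolic manifold. \emph{Amer. J. Math.}, 115:1139--1159, 1993.

\bibitem[BC13]{BC} N. Bergeron and L. Clozel. Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques. \emph{Invent. Math.}, 192:505--532, 2013.

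\bibitem[BLS92]{BLS} M. Burger, J.-S. Li, and P. Sarnak. Ramanujan duals and automorphic spectrum. \emph{Bull. Amer. Math. Soc.}, 26:253--257, 1992.

\bibitem[Bor66]{Borel} A. Borel. Density and maximality of arithmetic subgroups. \emph{J. Reine Angew. Math.}, 224:78--89, 1966.

\bibitem[BP89]{BP} A. Borel and G. Prasad. Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups. \emph{Publ. Math. IH\'ES}, 69:119--171, 1989.

\bibitem[BT11]{BT} M. Belolipetsky and S. Thomson. Systoles of hyperbolic manifolds. \emph{Algebr. Geom. Topol.}, 11:1455--1469, 2011.

\bibitem[Bus84]{Buser} P. Buser. On the bipartition of graphs. \emph{Discrete Appl. Math.}, 9:105--109, 1984.

\bibitem[Che75]{Cheng} S.-Y. Cheng. Eigenvalue comparison theorems and its geometric applications. \emph{Math. Z.}, 143:289--297, 1975.

\bibitem[Cor92]{Corlette} K. Corlette. Archimedean superrigidity and hyperbolic geometry. \emph{Ann. of Math.}, 135:165--182, 1992.

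\bibitem[Fei74]{Feit} W. Feit. On integral representations of finite groups. \emph{Proc. London Math. Soc.}, 29:633--683, 1974.

\bibitem[GL14]{GL} T. Gelander and A. Levit. Counting commensurability classes of hyperbolic manifolds. \emph{Geom. Funct. Anal.}, 24:1431--1447, 2014.

\bibitem[GPS88]{GPS} M. Gromov and I. Piatetski-Shapiro. Non-arithmetic groups in Lobachevsky spaces. \emph{Publ. Math. IH\'ES}, 66:93--103, 1988.

\bibitem[GS92]{GS} M. Gromov and R. Schoen. Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. \emph{Publ. Math. IH\'ES}, 76:165--246, 1992.

\bibitem[HM23]{HideMagee} W. Hide and M. Magee. Near optimal spectral gaps for hyperbolic surfaces. \emph{Ann. of Math.}, 198:791--824, 2023.

\bibitem[Kos69]{Kostant} B. Kostant. On the existence and irreducibility of certain series of representations. \emph{Bull. Amer. Math. Soc.}, 75:627--642, 1969.

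\bibitem[Kot88]{Kottwitz} R. Kottwitz. Tamagawa numbers. \emph{Ann. of Math.}, 127:629--646, 1988.

\bibitem[LM25]{LouderMagee} L. Louder and M. Magee. Strongly convergent unitary representations of limit groups. With an appendix by W. Hide and M. Magee. \emph{J. Funct. Anal.}, 288, 2025.

\bibitem[Mac52]{Macbeath} A. M. Macbeath. A theorem on non-homogeneous lattices. \emph{Ann. of Math.}, 56:269--293, 1952.

\bibitem[Mag24]{Magee} M. Magee. The limit points of the bass notes of arithmetic hyperbolic surfaces. Preprint, 2024.

\bibitem[Mor15]{Morris} D. Witte Morris. \emph{Introduction to Arithmetic Groups}. Deductive Press, 2015.

\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk. \emph{Algebraic Groups and Number Theory}. Academic Press, 1994.

\bibitem[Sar23]{Sarnak} P. Sarnak. Prescribing the spectra of locally uniform geometries. Chern Lectures, Berkeley, 2023.

\bibitem[Sch85]{Scharlau} W. Scharlau. \emph{Quadratic and Hermitian Forms}. Springer, 1985.

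\bibitem[Wei82]{Weil} A. Weil. \emph{Adeles and Algebraic Groups}. Birkh\"auser, 1982.

\end{thebibliography}
\end{document}
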